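\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bD}{\mathbb D}
\newcommand{\bE}{\mathbb E}
\newcommand{\bN}{\mathbb N}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\tX}{\widetilde X}
\newcommand{\can}{\mathrm{can}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}

\title{The fundamental group of algebraic threefolds of small slope}
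\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the $3$-dimensional analogue of Reid's conjecture on fundamental groups. If a smooth projective $3$-fold $X$ of general type satisfies
$$\vol(X)<\tfrac{26}{5}\chi(\omega_X),$$
then its topological fundamental group is finite or contains the fundamental group of a curve with finite index. No residual finiteness is assumed. The constant $\frac{26}{5}$ is optimal, as is shown by fibrations of genus $2$ over abelian surfaces.
\end{abstract}

\maketitle

\section{\bf Introduction}

The numerical invariants of a variety of general type restrict its topology, and the restrictions are strongest when the canonical volume is small. A classical problem in geography is to find the exact range of invariants in which the fundamental group is forced to be elementary.

For a smooth complex projective variety $X$ of dimension $n$, the two invariants in question are the Euler characteristic $\chi(\omega_X)$ and the {\it canonical volume}
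$$\vol(X)=\lim_{k\to\infty}\frac{n!\,h^0(X,kK_X)}{k^n}.$$
When $\chi(\omega_X)>0$, the ratio $\vol(X)/\chi(\omega_X)$ is called the {\it slope}. It does not change under birational maps or finite \'etale covers. We say that $\pi_1(X)$ {\it virtually comes from a curve} if some finite \'etale cover $X'$ of $X$ has a morphism onto a smooth curve $B'$ of positive genus inducing an isomorphism $\pi_1(X')\cong\pi_1(B')$.

In dimension $2$, Reid \cite{Reid} showed that a minimal surface of general type with $K^2<3\chi$ has an algebraic fundamental group which is finite or commensurable with that of a curve. He conjectured that the right threshold is $K^2<4\chi$. The conjecture contains the Severi inequality for surfaces of maximal Albanese dimension, proved by Pardini \cite{Par}.

The corresponding problem for $3$-folds is to find the largest $c$ such that $\vol(X)<c\chi(\omega_X)$ forces $\pi_1(X)$ to be finite or to come virtually from a curve. Earlier results concern the Albanese map, or $3$-folds very close to the Noether line $\vol=\frac43p_g-\frac{10}3$:
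\begin{enumerate}
\item Barja \cite{Bar} and Zhang \cite{Zh14} proved that $\vol(X)\geq 12\chi(\omega_X)$ if $X$ has maximal Albanese dimension.
\item For Albanese dimension $2$, the inequality $\vol(X)\geq 4\chi(\omega_X)$ was obtained in \cite{Bar} and, in the Gorenstein case, in \cite{Zh15}. See Jiang \cite{Jiang} for refinements of such inequalities.
\item Hu and Zhang \cite{HZ22} proved the optimal inequality $\vol(X)\geq\frac43\chi(\omega_X)$ for irregular $3$-folds.
\item Hu and Zhang \cite{HZ} also showed that $3$-folds on the Noether line with $p_g\geq 11$ are simply connected.
\end{enumerate}

Arguments with the Albanese map or with finite covers only see the finite quotients of $\pi_1(X)$, and this group need not be residually finite \cite{Tol}. As far as we know, no positive value of $c$ has been available for the topological fundamental group. In this paper we find the optimal one.

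\begin{thm}\label{main}
Let $X$ be a smooth projective $3$-fold of general type with
\begin{equation}\label{slope}
\vol(X)<\frac{26}{5}\chi(\omega_X).
\end{equation}
Then $\pi_1(X)$ is finite or virtually comes from a curve.
\end{thm}

The conclusion fails for infinitely many smooth canonically polarized $3$-folds with $K_X^3=\frac{26}5\chi(\omega_X)$; see Example \ref{ex}.

We argue according to the dimension $\gamma(X)$ of the $\gamma$-reduction, or Shafarevich map, of Campana and Koll\'ar (Subsection \ref{sec gamma}). The conclusion of Theorem \ref{main} holds exactly when $\gamma(X)\leq 1$. If $\gamma(X)=2$, then a unique compact curve passes through a very general point of the universal cover, and we denote its genus by $g(X)\geq2$. Set
$$c_g=\frac{12(g-1)(4g^2-2g+1)}{g(4g^2-1)}.$$
Thus $c_2=\frac{26}5$, $c_3=\frac{248}{35}$, and $c_g$ tends to $12$. Theorem \ref{main} is a consequence of the following inequalities.

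\begin{thm}\label{main2}
Let $X$ be a smooth projective $3$-fold of general type.
\begin{enumerate}
\item If $\gamma(X)=3$, then $\vol(X)\geq 6\chi(\omega_X)$.
\item If $\gamma(X)=2$ and $g(X)=g$, then $\vol(X)\geq c_g\chi(\omega_X)$. The constant $c_g$ is optimal for every $g\geq 2$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor}
Let $X$ be a smooth projective $3$-fold of general type.
\begin{enumerate}
\item If \eqref{slope} holds, then $\pi_1(X)$ is residually finite and the universal cover of $X$ is holomorphically convex.
\item If $\vol(X)<\frac43\chi(\omega_X)$, then $\pi_1(X)$ is finite.
\item If $\vol(X)<6\chi(\omega_X)$, then either the conclusion of Theorem \ref{main} holds, or $X$ is birationally fibred by curves of genus $2$ whose fundamental groups map trivially to $\pi_1(X)$.
\end{enumerate}
\end{cor}

\begin{remark}
The constant $6$ in Theorem \ref{main2}(1) is enough for our purpose, and we do not claim that it is optimal.
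\end{remark}

There are two difficulties in the proof. The first is the lack of finite covers. In Pardini's method \cite{Par} one passes to covers of large degree, where the local positivity of a line bundle becomes large (compare \cite{DD}) and the error terms become negligible. We work on the universal cover instead, and replace one fibre in a large finite cover by a sparse random set of fibres whose law is invariant under $\pi_1(X)$. The leading terms of $L^2$ pluricanonical forms along this set give a graded algebra, and hence a convex body in the sense of Okounkov and Lazarsfeld--Musta\c t\u a \cite{LM}. Von Neumann dimensions over a measure preserving action, as used for instance by Gaboriau \cite{Gab}, compare the expected size of this algebra with $\chi(\omega_X)$ and $\vol(X)$. This is done in Proposition \ref{average}, and it suffices for the case $\gamma(X)=3$.

The second difficulty is the constant in the case $\gamma(X)=2$. Clifford's theorem, applied as in Xiao's slope inequality \cite{Xiao}, only gives $4$. This value corresponds to a convex body which is a cone. We exclude cones by showing that the smallest horizontal slice of the body contains a copy of the largest one, scaled by almost $\frac1{2g-1}$ (Proposition \ref{shrink}). The ratio comes from the global log canonical threshold $\frac1{2g-2}$ of the canonical class of the fibre, through an iterated extension argument. The same invariant of the fibre was used for pencils of surfaces in \cite[Section 3]{CCJ}.

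Two questions are left open.

\begin{question}
Can one classify the $3$-folds with $\gamma(X)=2$ and $\vol(X)=\frac{26}5\chi(\omega_X)$? Is their fundamental group always $\bZ^4$?
\end{question}

\begin{question}
What is the optimal constant in Theorem \ref{main} in dimension at least $4$?
\end{question}

\section{\bf Preliminaries}

\subsection{Notation and conventions}\

We work over $\bC$. Throughout, $X$ is a smooth projective $3$-fold of general type, $\Gamma=\pi_1(X)$, and $\tX$ is the universal cover. Objects on $X$ and their pull-backs to $\tX$ are denoted by the same letter, and $K$ is the canonical bundle. A singular metric on a line bundle is written $e^{-\phi}$, and $\phi$ is called its {\it weight}.

For a line bundle $L$ on $X$, let $\HH(L)$ be the Hilbert space of holomorphic sections of $L$ on $\tX$ which are square integrable for smooth metrics pulled back from $X$. By the Cauchy estimates, such sections are bounded and tend to zero at infinity together with all their derivatives. In particular $\HH(L)\cdot\HH(L')\subseteq\HH(L+L')$. We put $\HH_k=\HH(kK)$.

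For $u\in\bR_{\geq0}^d$ we write $|u|=u_1+\dots+u_d$. We order $\bN^d$ first by $|\alpha|$, and then lexicographically by $(\alpha_d,\dots,\alpha_1)$. This order is compatible with addition, and each element has finitely many predecessors.

\subsection{The $\gamma$-reduction}\label{sec gamma}\

\begin{thm}[\cite{Cam}, \cite{Kol}]\label{gamma}
There is an almost holomorphic fibration $f\colon X\dashrightarrow Y$ such that, for a very general fibre $F$, every connected component of the preimage of $F$ in $\tX$ is compact, and is maximal among the connected compact analytic subsets of $\tX$.
\end{thm}

The number $\gamma(X)=\dim Y$ is a birational invariant. So is the genus $g(X)$ of these components when $\gamma(X)=2$. Note that $\gamma(X)=0$ if and only if $\Gamma$ is finite. The next lemma is well known.

\begin{lem}\label{gamma1}
We have $\gamma(X)=1$ if and only if $\Gamma$ virtually comes from a curve.
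\end{lem}

\begin{proof}
If $\Gamma$ virtually comes from a curve, then $\tX$ maps properly onto the disc or the plane, so $\gamma(X)=1$.

Conversely, if $\gamma(X)=1$, then $f$ is a morphism. The group $\Gamma$ is an extension of the orbifold fundamental group of the base by the image $G$ of $\pi_1(F)$ (see \cite{CKO}), and $G$ is finite. The orbifold group is infinite, so it contains with finite index the group of a curve of positive genus. Passing to the centralizer of $G$, we find a subgroup of finite index in $\Gamma$ which is a central extension of the group of such a curve by a finite group $Z$. The extension splits over an \'etale cover $B'$ of degree $|Z|$ of this curve. The image of a splitting defines the required cover $X'\to X$.
\end{proof}

\subsection{Two $L^2$ theorems}\

\begin{thm}[{\cite[Th\'eor\`eme 5.1]{Dem}}]\label{dbar}
Let $\omega$ be a K\"ahler form on $X$ and let $\phi$ be a weight on a line bundle $L$ over $\tX$ with $dd^c\phi\geq c\,\omega$ for some $c>0$. Then every $\bar\partial$-closed $(0,1)$-form $\xi$ with values in $K+L$ and $\int|\xi|^2e^{-\phi}<\infty$ can be written as $\xi=\bar\partial \sigma$ with $\int|\sigma|^2e^{-\phi}<\infty$.
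\end{thm}

\begin{thm}[{\cite{OT}, \cite[Theorem 3.1]{Siu}}]\label{OT}
Let $M$ be smooth and projective over a polydisc, let $t$ be one of the coordinates of the polydisc, and put $M_0=\{t=0\}$. Let $\phi$ be a plurisubharmonic weight on a line bundle $L$ over $M$. Then every holomorphic section $s_0$ of $(K_M+L)|_{M_0}$ with $\int_{M_0}|s_0|^2e^{-\phi}<\infty$ extends to a holomorphic section $s$ of $K_M+L$ with $\int_M|s|^2e^{-\phi}<\infty$.
\end{thm}

We will combine them with an elementary fact. Let $Z=\{z_1=\dots=z_d=0\}$ be a submanifold of codimension $d$, let $\phi\leq b\log\|z\|^2+O(1)$ near $Z$, and let $s$ be holomorphic near $Z$. Then
\begin{equation}\label{order}
|s|^2e^{-\phi}\ \text{locally integrable}\quad\Longrightarrow\quad \ord_Zs>b-d.
\end{equation}

\subsection{Von Neumann dimensions}\label{sec dim}\

Each $\HH(L)$ is a Hilbert $\Gamma$-module of finite von Neumann dimension $\dim_\Gamma\HH(L)$. By Atiyah's index theorem \cite{Ati} and the Bochner--Kodaira formula,
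\begin{equation}\label{atiyah}
\dim_\Gamma\HH(K+L)=\chi(X,K+L)\quad\text{for ample }L.
\end{equation}

\begin{lem}\label{chi}
If $\gamma(X)\geq2$, then $\chi(\omega_X)\leq\dim_\Gamma\HH_1$.
\end{lem}

\begin{proof}
Let $h^{p,q}_{(2)}$ be the $L^2$ Hodge numbers of $\tX$. Atiyah's theorem and duality give
$$\chi(\omega_X)=h^{3,0}_{(2)}-h^{2,0}_{(2)}+h^{1,0}_{(2)}-h^{0,0}_{(2)}.$$
If $h^{1,0}_{(2)}\neq0$, then $\tX$ has a proper holomorphic map onto the disc by Gromov's theorem \cite{Gro, ABR}, and so $\gamma(X)=1$. Hence $h^{1,0}_{(2)}=0$.
\end{proof}

We also need dimensions of random subspaces. Let $\Gamma$ act on a standard probability space $\Omega$, preserving the measure. A {\it random subspace} of a Hilbert $\Gamma$-module of finite dimension is a measurable $\Gamma$-equivariant family $V=(V_x)_{x\in\Omega}$ of closed subspaces. Its direct integral is a Hilbert module over the finite von Neumann algebra $L^\infty(\Omega)\rtimes\Gamma$. We again write $\dim_\Gamma V$ for its dimension. For a constant family this is the previous dimension. It is monotone and has the following properties (see \cite[Theorem 1.12]{Luck} and \cite{Gab}).
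\begin{enumerate}
\item[(D1)] If $T$ is a measurable, equivariant and uniformly bounded family of operators on $V$, then $\dim_\Gamma V=\dim_\Gamma\ker T+\dim_\Gamma\overline{\operatorname{im}T}$.
\item[(D2)] If $V^1\supseteq V^2\supseteq\cdots$ have zero intersection almost surely, then $\dim_\Gamma V^i\to0$.
\item[(D3)] Suppose that the ambient module is an orthogonal sum $\bigoplus_{i\in I}H_i$ of finite dimensional spaces, which $\Gamma$ permutes transitively, and that $o\in I$ has finite stabilizer $\Gamma_0$. If $V=\bigoplus V_i$ with $V_i\subseteq H_i$, then $\dim_\Gamma V=|\Gamma_0|^{-1}\bE(\dim V_o)$, where $\bE$ denotes expectation.
\end{enumerate}

\subsection{An inequality for concave sequences}\

Let $g\geq2$ and $n=g-1$. For $a=(a_0,\dots,a_n)$ put
$$Q(a)=4\sum_{j=0}^{n-1}(a_j^2+a_ja_{j+1}+a_{j+1}^2),\qquad N(a)=\sum_{j=0}^na_j^2 .$$
For $0\leq x\leq1$, let $c_g(x)$ be the value of $Q/N$ on the arithmetic progression with $a_0=1$ and $a_n=x$. The progression $(2g-1,\dots,3,1)$ shows that $c_g(\frac1{2g-1})=c_g$. Note also that
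\begin{equation}\label{cg}
\frac{12}g\leq 12-c_g=\frac{12(6g^2-4g+1)}{g(4g^2-1)}\leq\frac{18}g .
\end{equation}

\begin{lem}\label{concave}
Let $0<x\leq\frac1{2g-1}$, and let $a$ be a non-increasing concave sequence with $a_n\geq xa_0>0$. Then $Q(a)\geq c_g(x)N(a)$.
\end{lem}

\begin{proof}
Put
$$D(a)=12N(a)-Q(a)=6a_0^2+6a_n^2+2\sum_{j=0}^{n-1}(a_j-a_{j+1})^2 .$$
On the progression from $1$ to $y$ we have
$$\frac DQ=\frac{6(1+y^2)+2(1-y)^2/n}{4n(1+y+y^2)},$$
which decreases on $[0,1]$. So $c_g(y)$ increases. Put $c=c_g(x)$. Then $12-c\geq12/g$ by \eqref{cg}, and we have to prove $D(a)\leq(12-c)N(a)$.

Write $a=\ell+h$, where $\ell$ is the progression with the same end points as $a$. By the above, $D(\ell)\leq(12-c)N(\ell)$. The sequence $h$ is concave and vanishes at both ends. We may assume that it has a positive maximum $h_i$, with $0<i<n$. Summation by parts gives
$$D(a)-D(\ell)=2\sum_{j=1}^{n-1}h_j(2a_j-a_{j-1}-a_{j+1})\leq2h_i(a_{n-1}-a_n)\leq2h_ia_0 .$$
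On the other hand, $\ell_j\geq a_0\frac{n-j}n$ and $h_j\geq h_i\min\{\frac ji,\frac{n-j}{n-i}\}$. Hence
$$N(a)-N(\ell)\geq2\sum_j\ell_jh_j\geq2h_ia_0\cdot\frac{2n-i}6\geq\frac g3h_ia_0 .$$
Thus $(12-c)(N(a)-N(\ell))\geq4h_ia_0\geq D(a)-D(\ell)$.
\end{proof}

\section{\bf Leading terms along a sparse set of fibres}

In this section we assume that $d=\gamma(X)\in\{2,3\}$.

\subsection{The setting}\

Our statements are birational. We may therefore take for $X$ a resolution $\mu\colon X\to X_\can$ of the canonical model which carries an effective exceptional divisor whose negative is $\mu$-ample. Fix a very general fibre $F$ as in Theorem \ref{gamma}. It is a point or a smooth curve of genus at least $2$.

\begin{lem}\label{model}
\begin{enumerate}
\item There are a K\"ahler form $\omega$ and a weight $\phi_0$ on $K$ over $X$ such that $dd^c\phi_0\geq\omega$ and $\phi_0$ is smooth near $F$.
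\item $\dim_\Gamma\HH_k\leq\frac16\vol(X)k^3+O(k^2)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The fibres of $\mu$ are rationally chain connected \cite{HM}, so the exceptional locus is covered by rational curves. A rational curve lifts to compact curves in $\tX$. If it met $F$, it would lie in $F$ by Theorem \ref{gamma}, which is impossible. Hence $F$ is disjoint from the exceptional locus. Now write $K$ as the sum of an ample $\bQ$-divisor and an effective exceptional $\bQ$-divisor.

(2) Multiplying by pluricanonical forms on $X$ of bounded degree, we may assume that $kK_{X_\can}$ is Cartier. Let $P=\mu^*K_{X_\can}$. Since $\pi_1(X)\cong\pi_1(X_\can)$ by \cite{Tak}, the manifold $\tX$ is a resolution of the universal cover of $X_\can$. So every section of $kK$ on $\tX$ vanishes on the effective exceptional divisor $k(K-P)$. Division by its equation preserves square integrability, by the maximum principle and the compactness of $X$. Thus $\HH_k\cong\HH(kP)$. This space embeds in $\HH(K+A+kP)$, where $A$ is a fixed ample divisor with $K+A$ effective, and \eqref{atiyah} applies.
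\end{proof}

Let $\CC$ be the set of connected components of the preimage of $F$ in $\tX$. Fix $C\in\CC$, and let $\Gamma_0$ be its stabilizer, which is finite. Choose a small polydisc $\bD^d\subset Y$ centred at $f(F)$, with coordinates $z=(z_1,\dots,z_d)$. Each $C'\in\CC$ is the central fibre of a connected component $T_{C'}$ of the preimage of $\bD^d$, and $T_{C'}\to\bD^d$ is smooth and projective. Using $dz_1\wedge\dots\wedge dz_d$, we identify $K$ on $T_{C'}$ with the relative canonical bundle.

The direct image of $kK$ on $\bD^d$ is free and commutes with base change. After the choice of a frame, a section of $kK$ near $C'$ has an expansion
$$s=\sum_{\alpha\in\bN^d}z^\alpha\eta_\alpha,\qquad\eta_\alpha\in H^0(C',kK).$$
Let $\nu_{C'}(s)$ be the least $\alpha$ with $\eta_\alpha\neq0$. We call $z^\alpha\eta_\alpha$ the {\it leading term} of $s$ along $C'$. It does not depend on the frame, it is multiplicative, and it is compatible with the action of $\Gamma$. We have $|\nu_{C'}(s)|=\ord_{C'}s$.

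\subsection{Sparse sets and peak sections}\

Fix an integer $R\geq3$. It will tend to infinity at the end of the proof.

\begin{lem}\label{pole}
There is a $\Gamma_0$-invariant function $\psi\leq0$ on $\tX$ with compact support such that $dd^c\psi\geq-\frac12\omega$, such that $\psi\leq2R\log\|z\|^2+O(1)$ near $C$, and such that $\psi$ is smooth on $U\setminus C$ for some neighbourhood $U$ of $C$.
\end{lem}

\begin{proof}
By Theorem \ref{dbar} there is an ample line bundle $A$ on $X$ such that $\HH(A)$ has no base points. For an orthonormal basis $(s_j)$ of $\HH(A)$, the weight $\phi_A=\log\sum|s_j|^2$ is smooth and $\Gamma$-invariant. Hence $dd^c\phi_A\leq b\,\omega$ for some $b>0$.

Fix an integer $m\geq4R(b+1)$. Since $C$ is compact, the sections vanishing to order at least $m$ along $C$ form a closed subspace of finite codimension $r$. Choose the basis so that the $s_j$ with $j>r$ span this subspace, and put
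$$\psi_1=\log\sum_{j>r}|s_j|^2-\phi_A=\log\Big(1-\sum_{j\leq r}|s_j|^2e^{-\phi_A}\Big).$$
Then $\psi_1\leq0$, $dd^c\psi_1\geq-b\,\omega$, and $\psi_1\leq m\log\|z\|^2+O(1)$ near $C$. The second expression shows that $\psi_1$ and its derivatives tend to zero at infinity. In particular the poles of $\psi_1$ form a compact analytic set. By Theorem \ref{gamma}, $C$ is a connected component of this set.

Finite sums of members of a $\Gamma$-invariant partition of unity give cut-off functions $\rho$ which equal $1$ on arbitrarily large compact sets and have uniformly bounded $C^2$-norms. For a suitable one, $dd^c(\rho\psi_1)\geq-(b+1)\omega$. We take for $\psi$ the average of $\rho\psi_1/(2b+2)$ over $\Gamma_0$.
\end{proof}

Translating $\psi$, we obtain a function $\psi_{C'}$ for every $C'\in\CC$.

\begin{definition}
A subset $\Lambda\subseteq\CC$ is {\it sparse} if the functions $\psi_{C'}$ with $C'\in\Lambda$ have disjoint supports. For such $\Lambda$, put
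$$\HH_k^\alpha=\{s\in\HH_k\mid \nu_{C'}(s)\geq\alpha\text{ for all }C'\in\Lambda\}.$$
If $C\in\Lambda$, let $W_{k,\alpha}\subseteq H^0(C,kK)$ be the space of coefficients of $z^\alpha$ along $C$ of the elements of $\HH_k^\alpha$, and put
$$w_k(\Lambda)=\sum_\alpha\dim W_{k,\alpha},\qquad v(\Lambda)=\liminf_{k\to\infty}\frac{6\,w_k(\Lambda)}{k^3}.$$
These numbers are allowed to be infinite.
\end{definition}

Clearly $W_{k,\alpha}\cdot W_{l,\beta}\subseteq W_{k+l,\alpha+\beta}$.

\begin{lem}\label{peak}
Let $\Lambda\ni C$ be sparse. Let $k\geq3$, $|\alpha|\leq Rk$ and $0\neq\eta\in H^0(C,kK)$. Then some element of $\HH_k$ has leading term $z^\alpha\eta$ along $C$, and vanishes to order greater than $Rk$ along all other members of $\Lambda$. In particular $W_{k,\alpha}=H^0(C,kK)$.
\end{lem}

\begin{proof}
The weight $\phi=(k-1)(\phi_0+\sum_{C'\in\Lambda}\psi_{C'})$ on $(k-1)K$ has curvature at least $\frac12\omega$. Take a section $s$ on $T_C$ with leading term $z^\alpha\eta$, and a cut-off function $\rho$ which equals $1$ near $C$ and has support close to $C$. Then $\phi$ is smooth on the support of $\bar\partial(\rho s)$. Solve $\bar\partial \sigma=\bar\partial(\rho s)$ by Theorem \ref{dbar}. Since $\phi$ is bounded above by a smooth invariant weight, $\rho s-\sigma\in\HH_k$. By \eqref{order}, $\sigma$ vanishes along every member of $\Lambda$ to order greater than $2R(k-1)-d\geq Rk$.
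\end{proof}

\subsection{Averaging over sparse sets}\

The next proposition reduces Theorem \ref{main2} to a statement about one sparse set at a time. No measurability questions will arise after it.

\begin{prop}\label{average}
Let $c>0$. If $v(\Lambda)\geq c\,w_1(\Lambda)$ for every sparse set $\Lambda\ni C$, then $\vol(X)\geq c\,\chi(\omega_X)$.
\end{prop}

\begin{proof}
Call two distinct members of $\CC$ {\it neighbours} if the supports of their functions $\psi_{C'}$ meet. Every member has the same finite number of neighbours. Let $\Omega=[0,1]^{\CC}$ with the product measure, and let $\Lambda$ consist of those members whose coordinate exceeds the coordinates of all their neighbours. This is an equivariant random sparse set. It is almost surely non-empty, since $\CC$ is infinite and distant members belong to $\Lambda$ independently, with the same positive probability. On the event $C\notin\Lambda$ we put $W_{k,\alpha}=0$ and $w_k=v=0$.

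Taking the coefficients of $z^\alpha$ along the members of $\Lambda$ defines an equivariant family of operators
$$\HH_k^\alpha\longrightarrow\bigoplus_{C'\in\Lambda}H^0(C',kK)\subseteq\bigoplus_{C'\in\CC}H^0(C',kK)$$
into the Hilbert sum. It is uniformly bounded by the Cauchy estimates, because the sets $T_{C'}$ are disjoint. Its kernel is $\HH_k^{\alpha'}$, where $\alpha'$ is the successor of $\alpha$. Let $I_{k,\alpha}$ be the closure of its image. As $\bigcap_\alpha\HH_k^\alpha=0$ almost surely, (D1) and (D2) give
$$\dim_\Gamma\HH_k=\sum_\alpha\dim_\Gamma I_{k,\alpha}.$$

The space $I_{1,\alpha}$ is contained in the sum of its projections to the spaces $H^0(C',K)$, and its projection to $H^0(C,K)$ is $W_{1,\alpha}$. By Lemma \ref{chi} and (D3),
\begin{equation}\label{upper}
\chi(\omega_X)\leq\dim_\Gamma\HH_1\leq|\Gamma_0|^{-1}\bE(w_1).
\end{equation}

In the other direction, $I_{k+3,\alpha}$ contains the sum of its intersections with the spaces $H^0(C',(k+3)K)$. If $C\in\Lambda$, then Lemma \ref{peak} gives $p\in\HH_3$ which is non-zero on $C$ and vanishes on the other members of $\Lambda$. Multiplication by $p$ shows that
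$$p|_C\cdot W_{k,\alpha}\subseteq I_{k+3,\alpha}\cap H^0(C,(k+3)K).$$
Hence $|\Gamma_0|^{-1}\bE(w_k)\leq\dim_\Gamma\HH_{k+3}$ by (D3). Fatou's lemma and Lemma \ref{model}(2) now give $|\Gamma_0|^{-1}\bE(v)\leq\vol(X)$. Together with \eqref{upper}, this proves the proposition.
\end{proof}

\subsection{Removing base points on the fibre}\

In this subsection $d=2$, the curve $C$ has genus $g$, and $\Lambda\ni C$ is sparse. Call $u\in\bQ_{\geq0}^2$ {\it effective} if $W_{k,ku}\neq0$ for some $k>0$. Call it {\it free} if $W_{k,ku}$ has no base points on $C$ for some $k>0$. By Lemma \ref{peak}, the origin is free. Put
$$\epsilon=\frac2R,\qquad\theta=\frac{1-\epsilon}{2g-2},\qquad\theta'=1-\theta-\epsilon,\qquad x_R=\frac{\theta}{1+\theta+2\epsilon}.$$
These numbers are positive. Moreover $x_R<\frac1{2g-1}$, and $x_R\to\frac1{2g-1}$ as $R\to\infty$.

\begin{prop}\label{shrink}
If $u$ is effective, then $x_Ru$ is a limit of free points.
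\end{prop}

\begin{proof}
It suffices to show that if $y$ is free, then so is
$$y'=\frac{\theta u+\theta'y}{2+\epsilon}.$$
Indeed, $y\mapsto y'$ is a contraction with fixed point $x_Ru$, and we can iterate it starting from the origin.

\medskip
\noindent{\bf Step 1.} A weight on $K$.

Choose $s_0\in\HH_k^{ku}$ with leading term $z^{ku}\eta_0$ along $C$. Choose $s_1,\dots,s_r\in\HH_l^{ly}$ with leading terms $z^{ly}\eta_i$ along $C$, where $\eta_1,\dots,\eta_r$ have no common zero. Put
$$\phi=\frac\theta k\log|s_0|^2+\frac{\theta'}l\log\sum_{i=1}^r|s_i|^2+\epsilon\phi_0 .$$
This is a weight on $K$ over $\tX$ with $dd^c\phi\geq\epsilon\omega$. It is bounded above by a smooth invariant weight, because the $s_i$ are bounded. Put $b=\theta u+\theta'y$, and let $\beta=\lfloor b\rfloor\in\bN^2$. Near every member of $\Lambda$ we have
\begin{equation}\label{lelong}
\phi\leq|b|\log\|z\|^2+O(1).
\end{equation}

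\medskip
\noindent{\bf Step 2.} For every non-zero $\eta\in H^0(C,2K)$, there is a section $s$ of $2K$ near $C$ with leading term $z^\beta\eta$ such that $|s|^2e^{-\phi}$ is integrable.

Take an integer $m$ larger than $|ku|$, $|ly|$ and $|\beta|$, and put $\tau(\alpha)=m\alpha_1+(m+1)\alpha_2$. If $|\alpha|<m$ and $\alpha'\neq\alpha$, then $\tau(\alpha')\neq\tau(\alpha)$, and $\tau(\alpha')>\tau(\alpha)$ if and only if $\alpha'>\alpha$.

Let $M$ be the pull-back of $T_C\to\bD^2$ by the map
$$\bD\times\bD^2\to\bD^2,\qquad(t,\zeta)\mapsto z=(t^m\zeta_1,t^{m+1}\zeta_2).$$
Then $M_0=\bD^2\times C$, and $K_M$ is identified with the pull-back of $K$. The sections $t^{-\tau(ku)}s_0$ and $t^{-\tau(ly)}s_i$ are holomorphic on $M$. They restrict to $\zeta^{ku}\eta_0$ and $\zeta^{ly}\eta_i$ on $M_0$. Therefore $\phi-\tau(b)\log|t|^2$ extends to a plurisubharmonic weight $\widetilde\phi$ on $M$. Up to a smooth weight pulled back from $C$, its restriction to $M_0$ is
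$$b_1\log|\zeta_1|^2+b_2\log|\zeta_2|^2+\frac\theta k\log|\eta_0|^2 .$$
The divisor $\frac\theta k\operatorname{div}(\eta_0)$ has degree $\theta(2g-2)<1$, and $\beta_i-b_i>-1$. So $|\zeta^\beta\eta|^2e^{-\widetilde\phi}$ is integrable on $M_0$. By Theorem \ref{OT}, $\zeta^\beta\eta$ extends to a section $\widetilde s$ of $2K$ on $M$ with $\int_M|\widetilde s|^2e^{-\widetilde\phi}<\infty$.

The unit circle acts on $M$ over $T_C$ by $(t,\zeta)\mapsto(\lambda t,\lambda^{-m}\zeta_1,\lambda^{-m-1}\zeta_2)$, and it preserves $\widetilde\phi$. After averaging, we may assume that $\widetilde s$ transforms by the same character as $\zeta^\beta$. Its expansion in the pulled back frame is then
$$\widetilde s=\sum_{\tau(\alpha)\geq\tau(\beta)}t^{\tau(\alpha)-\tau(\beta)}\zeta^\alpha\xi_\alpha=t^{-\tau(\beta)}\sum_{\alpha\geq\beta}z^\alpha\xi_\alpha,\qquad\xi_\beta=\eta .$$
For $t\neq0$, the fibre of $M$ over $t$ is a neighbourhood of $C$ in $T_C$. By Fubini's theorem, $s=\sum z^\alpha\xi_\alpha$ has the required properties on almost every such fibre.

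\medskip
\noindent{\bf Step 3.} There is $s'\in\HH_2$ with leading term $z^\beta\eta$ along $C$ which vanishes to order greater than $|b|-2$ along the other members of $\Lambda$.

Let $\rho$ be a cut-off function which equals $1$ near $C$ and has support close to $C$. The weight $\phi+\epsilon\psi$ has curvature at least $\frac\epsilon2\omega$. The form $\bar\partial(\rho s)$ is square integrable for this weight, by Step 2 and because $\psi$ is smooth on its support. Solve $\bar\partial \sigma=\bar\partial(\rho s)$ by Theorem \ref{dbar}, and put $s'=\rho s-\sigma\in\HH_2$. By \eqref{order} and \eqref{lelong}, $\sigma$ vanishes to order greater than $|b|-2$ along every member of $\Lambda$. Along $C$ its order is greater than $|b|+2R\epsilon-2>|\beta|$, so $s'$ and $s$ have the same leading term there.

\medskip
\noindent{\bf Step 4.} The point $y'$ is free.

Let $j$ be sufficiently large and divisible, and let $0\neq\eta'\in H^0(C,j\epsilon K)$. Since $|b-\beta|<2=R\epsilon$, Lemma \ref{peak} gives $p\in\HH_{j\epsilon}$ with leading term $z^{j(b-\beta)}\eta'$ along $C$ and with order greater than $2j$ along the other members of $\Lambda$. Then $(s')^jp$ has leading term $z^{jb}\eta^j\eta'$ along $C$, and order greater than $j|b|$ along the other members. Hence
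$$\eta^j\eta'\in W_{j(2+\epsilon),\,jb}.$$
Here $\eta$ and $\eta'$ are arbitrary, and the systems $|2K_C|$ and $|j\epsilon K_C|$ have no base points. So $y'=b/(2+\epsilon)$ is free.
\end{proof}

\section{\bf Proof of theorems}

We keep the notation of the previous section and fix a sparse set $\Lambda\ni C$. To verify the hypothesis of Proposition \ref{average}, we may assume that $v(\Lambda)<\infty$.

We use two facts from convex geometry. Let $S\subseteq\bZ_{>0}\times\bN^3$ be a semigroup which generates $\bZ^4$. Let $S_k\subseteq\bN^3$ be its part of degree $k$, and let $\Delta(S)$ be the closure of $\bigcup_k\frac1kS_k$. This set is convex. Applying \cite[Proposition 2.1]{LM} to finitely generated subsemigroups, we get
\begin{equation}\label{okounkov}
\liminf_{k\to\infty}\frac{\#S_k}{k^3}\geq\vol\Delta(S),
\end{equation}
where $\vol$ now denotes Euclidean volume. Next, let $P\subseteq\bR^d$ be a convex set containing the simplex $\Sigma_R=\{u\in\bR^d_{\geq0}\mid|u|\leq R\}$. Then $P+[0,1]^d\subseteq(1+\frac dR)P$, and so
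\begin{equation}\label{lattice}
\#(P\cap\bZ^d)\leq\Big(1+\frac dR\Big)^d\vol P .
\end{equation}

\subsection{Case $\gamma(X)=3$}\

\begin{prop}\label{d3}
If $\gamma(X)=3$, then $v(\Lambda)\geq6(1+\frac3R)^{-3}w_1(\Lambda)$.
\end{prop}

\begin{proof}
Here $C$ is a point. Consider the semigroup $S=\{(k,\alpha)\mid W_{k,\alpha}\neq0\}$, for which $\#S_k=w_k(\Lambda)$. By Lemma \ref{peak}, it generates $\bZ^4$ and $\Delta(S)\supseteq\Sigma_R$. Since $S_1\subseteq\Delta(S)\cap\bZ^3$, the assertion follows from \eqref{okounkov} and \eqref{lattice}.
\end{proof}

\subsection{Case $\gamma(X)=2$}\

\begin{prop}\label{d2}
If $\gamma(X)=2$ and $g(X)=g$, then
$$v(\Lambda)\geq c_g(x_R)\Big(1+\frac2R\Big)^{-2}w_1(\Lambda).$$
\end{prop}

\begin{proof}
{\bf Step 1.} The convex body.

Non-zero spaces of sections $U,U'$ on the curve $C$ satisfy $\dim UU'\geq\dim U+\dim U'-1$. Hence
$$S=\{(k,\alpha,j)\mid0\leq j<\dim W_{k,\alpha}\}$$
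is a semigroup, and $\#S_k=w_k(\Lambda)$. For $0\leq t\leq2g-2$ put
$$\Delta_t=\{u\in\bR^2\mid(u,t)\in\Delta(S)\}.$$
These closed convex sets decrease with $t$, and $\Delta_0$ is the closure of the set of effective points. By Lemma \ref{peak}, $S$ generates $\bZ^4$ and every $\Delta_t$ contains $\Sigma_R$. By \eqref{okounkov}, we have $v(\Lambda)\geq6\vol\Delta(S)$. In particular $\Delta(S)$ is bounded.

\medskip
\noindent{\bf Step 2.} If $W_{k,\alpha}\neq0$ has moving part $G$, then $\alpha/k\in\Delta_{\deg G/k}$.

Put $l=k+2$. Then $W_{l,0}=H^0(C,lK)$ by Lemma \ref{peak}, and $H^1(C,lK+(i-1)G)=0$ for all $i\geq0$. By the base point free pencil trick,
$$\dim W_{ik+l,\,i\alpha}\geq\dim\big(W_{k,\alpha}^{\,i}\cdot W_{l,0}\big)=h^0(C,lK+iG)>i\deg G .$$
Thus $(ik+l,i\alpha,i\deg G)\in S$, and we let $i\to\infty$.

\medskip
\noindent{\bf Step 3.} The inequality.

Let $a_j=(\vol\Delta_{2j})^{1/2}$ for $0\leq j\leq g-1$. If $\dim W_{1,\alpha}>j$, then the moving part of $W_{1,\alpha}\subseteq H^0(C,K_C)$ has degree at least $2j$ by Clifford's theorem. So $\alpha\in\Delta_{2j}$ by Step 2, and \eqref{lattice} gives
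$$w_1(\Lambda)\leq\sum_{j=0}^{g-1}\#(\Delta_{2j}\cap\bZ^2)\leq\Big(1+\frac2R\Big)^2N(a).$$

By the Brunn--Minkowski inequality, the function $t\mapsto(\vol\Delta_t)^{1/2}$ is concave. Comparing it with its chord on each interval $[2j,2j+2]$, we get
$$v(\Lambda)\geq6\int_0^{2g-2}\vol\Delta_t\,dt\geq Q(a).$$

Finally, free points lie in $\Delta_{2g-2}$ by Step 2. Proposition \ref{shrink} therefore gives $x_R\Delta_0\subseteq\Delta_{2g-2}$, whence $a_{g-1}\geq x_Ra_0$. By Lemma \ref{concave}, $Q(a)\geq c_g(x_R)N(a)$.
\end{proof}

\subsection{Examples}\

The following double covers are analogues, over an abelian surface, of Kobayashi's $3$-folds \cite{Kob}.

\begin{example}\label{ex}
Let $g\geq2$, and let $L$ be an ample line bundle on an abelian surface $A$. Let $P$ be the projective completion of the total space of $2L$, with zero section $E_0$ and section at infinity $E_\infty$. Then
$$E_0\sim E_\infty+2L,\qquad E_0|_{E_0}\sim2L,\qquad K_P\sim-E_0-E_\infty .$$
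Choose $h\in H^0(A,(4g+2)L)$ with smooth zero divisor. The equation $x^{2g+1}=h$ in the total space of $2L$ defines a smooth divisor $B\in|(2g+1)E_0|$ disjoint from $E_\infty$. Since
$$B+E_\infty\sim2\big((g+1)E_\infty+(2g+1)L\big),$$
there is a smooth double cover $X\to P$ branched along $B+E_\infty$. Its canonical class is the pull-back of the ample divisor $(g-1)E_0+L$. We find
\begin{align*}
K_X^3&=2(g-1)(4g^2-2g+1)L^2,\\
\chi(\omega_X)&=\sum_{j=0}^{g-1}\chi\big(A,(2j+1)L\big)=\frac{g(4g^2-1)}6L^2 .
\end{align*}
Thus $K_X^3=c_g\chi(\omega_X)$. For $g=2$ the invariants are $K_X^3=26L^2$ and $\chi(\omega_X)=5L^2$.

The general fibre of $X\to A$ has genus $g$. The fibre over a zero of $h$ is the completion of the cuspidal curve $y^2=x^{2g+1}$, which is simply connected. So the fundamental group of a general fibre maps trivially to $\pi_1(X)$. On the other hand, the map $\tX\to\bC^2$ contracts every connected compact analytic subset. Hence $\gamma(X)=2$ and $g(X)=g$.
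\end{example}

\subsection{Proof of main theorems}\

\begin{proof}[Proof of Theorem \ref{main2}]
Combine Proposition \ref{average} with Proposition \ref{d3} or Proposition \ref{d2}, and let $R\to\infty$. In the second case $c_g(x_R)\to c_g$. The constant $c_g$ is optimal by Example \ref{ex}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Inequality \eqref{slope} implies $\chi(\omega_X)>0$. We have $c_2=\frac{26}5$, and $c_g\geq6$ for $g\geq3$ by \eqref{cg}. So Theorem \ref{main2} shows that $\gamma(X)\leq1$, and Lemma \ref{gamma1} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) Fundamental groups of curves are residually finite. The manifold $\tX$ is either compact, or proper over the disc or the plane.

(2) Otherwise, by Theorem \ref{main}, $X$ has an irregular finite \'etale cover. This cover has slope less than $\frac43$, which contradicts the inequality of \cite{HZ22} quoted in the introduction.

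(3) If $\gamma(X)\geq2$, then $\gamma(X)=2$ and $g(X)=2$ by Theorem \ref{main2}. The curve $C$ of genus $2$ is an \'etale cover of the fibre $F$, which has genus at least $2$. So $C\to F$ is an isomorphism, which means that $\pi_1(F)$ maps trivially to $\pi_1(X)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABR} D. Arapura, P. Bressler, M. Ramachandran, {\it On the fundamental group of a compact K\"ahler manifold}, Duke Math. J. {\bf 68} (1992).

\bibitem{Ati} M. F. Atiyah, {\it Elliptic operators, discrete groups and von Neumann algebras}, Ast\'erisque {\bf 32--33} (1976).

\bibitem{Bar} M. A. Barja, {\it Generalized Clifford--Severi inequality and the volume of irregular varieties}, Duke Math. J. {\bf 164} (2015).

\bibitem{Cam} F. Campana, {\it Remarques sur le rev\^etement universel des vari\'et\'es k\"ahl\'eriennes compactes}, Bull. Soc. Math. France {\bf 122} (1994).

\bibitem{CKO} F. Catanese, J. Keum, K. Oguiso, {\it Some remarks on the universal cover of an open K3 surface}, Math. Ann. {\bf 325} (2003).

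\bibitem{CCJ} J. A. Chen, M. Chen, C. Jiang, {\it The Noether inequality for algebraic $3$-folds}, with an appendix by J. Koll\'ar, Duke Math. J. {\bf 169} (2020).

\bibitem{Dem} J.-P. Demailly, {\it Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup. {\bf 15} (1982).

\bibitem{DD} G. Di Cerbo, L. F. Di Cerbo, {\it On Seshadri constants of varieties with large fundamental group}, Ann. Sc. Norm. Super. Pisa Cl. Sci. {\bf 19} (2019).

\bibitem{Gab} D. Gaboriau, {\it Invariants $\ell^2$ de relations d'\'equivalence et de groupes}, Publ. Math. IH\'ES {\bf 95} (2002).

\bibitem{Gro} M. Gromov, {\it Sur le groupe fondamental d'une vari\'et\'e k\"ahl\'erienne}, C. R. Acad. Sci. Paris S\'er. I {\bf 308} (1989).

\bibitem{HM} C. D. Hacon, J. McKernan, {\it On Shokurov's rational connectedness conjecture}, Duke Math. J. {\bf 138} (2007).

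\bibitem{HZ22} Y. Hu, T. Zhang, {\it Noether--Severi inequality and equality for irregular threefolds of general type}, J. Reine Angew. Math. {\bf 787} (2022).

\bibitem{HZ} Y. Hu, T. Zhang, {\it Algebraic threefolds of general type with small volume}, arXiv:2204.02222.

\bibitem{Jiang} Z. Jiang, {\it On Severi type inequalities}, Math. Ann. {\bf 379} (2021).

\bibitem{Kob} M. Kobayashi, {\it On Noether's inequality for threefolds}, J. Math. Soc. Japan {\bf 44} (1992).

\bibitem{Kol} J. Koll\'ar, {\it Shafarevich maps and plurigenera of algebraic varieties}, Invent. Math. {\bf 113} (1993).

\bibitem{LM} R. Lazarsfeld, M. Musta\c t\u a, {\it Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 42} (2009).

\bibitem{Luck} W. L\"uck, {\it $L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem{OT} T. Ohsawa, K. Takegoshi, {\it On the extension of $L^2$ holomorphic functions}, Math. Z. {\bf 195} (1987).

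\bibitem{Par} R. Pardini, {\it The Severi inequality $K^2\geq4\chi$ for surfaces of maximal Albanese dimension}, Invent. Math. {\bf 159} (2005).

\bibitem{Reid} M. Reid, {\it $\pi_1$ for surfaces with small $K^2$}, in: Algebraic geometry (Copenhagen, 1978), Lecture Notes in Math. {\bf 732}, Springer, 1979.

\bibitem{Siu} Y.-T. Siu, {\it Extension of twisted pluricanonical sections with plurisubharmonic weight and invariance of semipositively twisted plurigenera for manifolds not necessarily of general type}, in: Complex geometry (G\"ottingen, 2000), Springer, 2002.

\bibitem{Tak} S. Takayama, {\it Local simple connectedness of resolutions of log-terminal singularities}, Internat. J. Math. {\bf 14} (2003).

\bibitem{Tol} D. Toledo, {\it Projective varieties with non-residually finite fundamental group}, Publ. Math. IH\'ES {\bf 77} (1993).

\bibitem{Xiao} G. Xiao, {\it Fibered algebraic surfaces with low slope}, Math. Ann. {\bf 276} (1987).

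\bibitem{Zh14} T. Zhang, {\it Severi inequality for varieties of maximal Albanese dimension}, Math. Ann. {\bf 359} (2014).

\bibitem{Zh15} T. Zhang, {\it Geography of irregular Gorenstein $3$-folds}, Canad. J. Math. {\bf 67} (2015).

\end{thebibliography}

\end{document}
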